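\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[Rectifiers in arbitrary parametric degree]{Rectifiers and zeta-data for the Jacquet-Langlands correspondence in arbitrary parametric degree}
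\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a non-Archimedean local field and $G$ be an inner form of $G^*=\GL_n$ over $F$. We determine the Jacquet-Langlands correspondence for all discrete series representations in terms of extended simple types. There is no restriction on the residual characteristic, the ramification or the parametric degree, and no unramified twist is left undetermined. For essentially tame representations, we show that the resulting rectifier is the product of explicit zeta-data and an explicit unramified character of order at most two. This extends a theorem of Tam for parametric degree $n$, where the last factor is trivial.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be an inner form of $G^*=\GL_n$ over a non-Archimedean local field. For essentially tame representations of parametric degree $n$, Bushnell and Henniart \cite{BH11} described the Jacquet-Langlands correspondence by a character called the rectifier, and Tam \cite{Tam} factorized this character into $\zeta$-data in the sense of Langlands and Shelstad \cite{LS}.

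In this paper we extend the factorization to every parametric degree. The correspondence itself has to be computed first, since in smaller parametric degree and positive level it was known only up to an unramified twist. Our computation does not use tameness, and so it describes the correspondence on the whole discrete series.

\subsection{Background}

Let $F$ be a non-Archimedean local field of any characteristic, with residual characteristic $p$. Write $G(F)=A^\times$, where $A=\mathrm{Mat}_m(D)$ and $D$ is a central division algebra of degree $n/m$ over $F$. The Jacquet-Langlands correspondence \cite{DKV,Ba} is the bijection $JL$ from the discrete series of $G^*(F)$ to that of $G(F)$ such that
\begin{equation}\label{JL}
\Theta_{JL(\pi)}(y)=(-1)^{n-m}\Theta_\pi(y^*)
\end{equation}
whenever $y$ and $y^*$ are elliptic regular with the same reduced characteristic polynomial.

Each discrete series representation is the generalized Steinberg representation $\St_r(\rho)$ of a segment of length $r$ centered at a supercuspidal representation $\rho$. By \cite{DKV,Ta,Ba},
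\begin{equation}\label{segments}
JL(\St_u(\sigma))=\rho\quad\Longrightarrow\quad JL(\St_{ru}(\sigma))=\St_r(\rho).
\end{equation}
To describe $JL$ is therefore to give the extended maximal simple type of $\sigma$ in terms of that of an arbitrary supercuspidal representation $\rho$ of $G(F)$. This is the problem as posed in \cite[Section 1.1]{SS19}. The integer $n/u$ is the parametric degree of $\rho$.

The problem has been solved in the following cases:
\begin{itemize}
\item level zero \cite{SZ05,BH0};
\item $u=1$ and $\rho$ essentially tame \cite{BH11};
\item $u=1$, $p$ odd and $\rho$ totally wildly ramified \cite{BH05,BH18};
\item $\rho$ simple supercuspidal \cite{IT}.
\end{itemize}
Up to an unramified twist, it was solved by S\'echerre and Stevens \cite{SS19} for essentially tame $\rho$, and by Dotto \cite{Do} in general.

\subsection{Main results}

A supercuspidal representation of $G(F)$ contains a simple character $\theta$, attached to a field $E_0=F[\beta]$. It can be written as $\pi(\kappa,\chi)$, where $\kappa$ is an extension of the Heisenberg representation of $\theta$ to the normalizer of $\theta$, and $\chi$ is a tamely ramified character of $E^\times$ which is regular over $E_0$. Here $E/E_0$ is unramified and $[E:F]=n/u$. The transfer of $\theta$ to $G^*(F)$ gives in the same way discrete series representations $\pi^*(\kappa^*,\chi)$. These constructions are recalled in Section \ref{sec types}.

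We compare $\kappa$ and $\kappa^*$ on \emph{associated} elements $x$ and $x^*$ (Definition \ref{def assoc}). Such elements have a common norm $\nr(x)\in E^\times/U_E^1$. The comparison uses a \emph{regularized trace} $\tr^\natural$, which is the trace multiplied by an explicit sign and an explicit power of the residual cardinality $q$, see (\ref{regtrace}). Put $n_0=n/[E_0:F]$ and $m_0=\gcd(m,n_0)$.

\begin{thm}\label{thm A}
Let $\kappa$ and $\kappa^*$ be as above.
\begin{enumerate}[(i)]
\item There is a unique tamely ramified character $\nu$ of $E^\times$ such that
\begin{equation}\label{def nu}
(-1)^{m-m_0}\,\nu(\nr x)\,\tr^\natural\kappa(x)=(-1)^{n-n_0}\,\tr^\natural\kappa^*(x^*)
\end{equation}
for all associated elements $x$ and $x^*$.
\item For every regular $\chi$, the character $\chi\nu$ is regular and
$$JL(\pi^*(\kappa^*,\chi))=\pi(\kappa,\chi\nu).$$
\end{enumerate}
\end{thm}

Proposition \ref{support} gives the extended maximal simple type of the representation $\sigma$ with $\pi^*(\kappa^*,\chi)=\St_u(\sigma)$. Together with (\ref{segments}), this determines $JL$ completely.

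When $E/F$ is tamely ramified, the Weil representation normalizes $\kappa$ and $\kappa^*$. An admissible pair $(E/F,\xi)$ of degree $n/u$, with $u$ prime to $m$, then defines a supercuspidal representation ${}_D\Pi_\xi$ of $G(F)$ and a discrete series representation ${}_F\Pi_\xi$ of $G^*(F)$. Every essentially tame supercuspidal representation of $G(F)$ arises in this way, and for $u=1$ these are the parametrizations of \cite{BH11}. Let $\Phi$ be the root system of $\mathrm{Res}_{E/F}\mathbb{G}_m$ in $\GL_{n/u}$. The following is a short form of Theorem \ref{main}.

\begin{thm}\label{thm B}
There are explicit $\zeta$-data $\{\zeta_{\alpha,\xi}\}_{\alpha\in\Phi}$ and an explicit sign $\varepsilon$ such that $JL({}_F\Pi_\xi)={}_D\Pi_{\xi\cdot{}_D\nu_\xi}$, where
$${}_D\nu_\xi=\varepsilon^{v_E}\prod_{[\alpha]\in\Gamma_F\backslash\Phi}\zeta_{\alpha,\xi}|_{E^\times}.$$
We have $\varepsilon=1$ if $u$ is odd or $p=2$.
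\end{thm}

The case $u=1$, $\mathrm{char}(F)=0$ is the main theorem of \cite{Tam}. For even $u$ the sign cannot always be absorbed into the $\zeta$-data (Remark \ref{example}). In the wildly ramified case, our description of $\nu$ is the ratio of traces (\ref{def nu}), and we claim no factorization.

\subsection{Relation with previous results}

Theorem \ref{thm A} includes the two cases set aside in the introduction of \cite{BH18}, namely $p=2$ and parametric degree less than $n$. The later work on regular supercuspidal representations \cite{To,CO} concerns, for inner forms of $\GL_n$, the essentially tame case with $u=1$.

We use the existence of $JL$ and its preservation of endo-classes \cite{SS19,Do}, but not the values of the rectifiers found in \cite{BH11,Tam}. Several of our tools come from earlier work.
\begin{itemize}
\item Bushnell and Henniart compare two inner forms by a conjugation over the completed maximal unramified extension in \cite{BH05,BH18}. They need an invariant character of a Lagrangian subgroup, which may fail to exist when $p=2$. We apply the conjugation to a single coset of the group $H^1$, and need no such character.
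\item Descent to the centralizer of an unramified field is used in \cite{BH11,Do}. Character formulas for non-cuspidal discrete series were obtained from pseudo-coefficients in \cite{Br,BrS}.
\item Unramified base change of large prime degree, combined with the Glauberman correspondence, is used by Cotner and Feng \cite{Cot,CF} for the parameters of tame supercuspidal representations. We use it to pass from large residue fields to small ones.
\item The decomposition by roots in Section \ref{sec modules} follows \cite{Tam}, where $u=1$.
\end{itemize}

\subsection{Notations}

For a local field $F$, we write $\mathfrak{o}_F$, $\mathfrak{p}_F$, $\kk_F$, $v_F$, $U_F^1$ and $\Gamma_F$ for the ring of integers, its maximal ideal, the residue field, the valuation, the 1-units and the absolute Galois group. We fix a prime element $\varpi_F$ and put $q=\#\kk_F$. The group $\bmu_F$ of roots of unity of order prime to $p$ is identified with $\kk_F^\times$. Additive characters $\psi_F$ are trivial on $\mathfrak{p}_F$ but not on $\mathfrak{o}_F$.

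A hereditary order $\fA$ has radical $\fP_\fA$, unit groups $U_\fA\supset U^1_\fA$, normalizer $\fK_\fA$ and valuation $v_\fA$. The $\theta$-isotypic subspace of a representation $\pi$ is $\pi^\theta$. The torsion number of $\pi$ is the number of unramified characters of $F^\times$ which fix it under twisting. Averages over compact groups are taken with total mass 1.

\section{Some basic setups}

\subsection{Embedding conditions}\label{sec emb}

A \emph{datum} consists of a simple pair $(0,\beta)$ over $F$ with a potential simple character \cite[Section 1.2]{BSS}, together with an unramified extension $E$ of $E_0=F[\beta]$ such that $[E:F]$ divides $n$. We allow $\beta=0$, in which case the simple characters are the trivial characters of the groups $U^1_\fA$. Put
$$k=[E:E_0],\quad e=e(E/F),\quad f=f(E/F),\quad u=n/[E:F],$$
so that $n_0=ku$. Let $K/F$ be the maximal unramified subextension of $E/F$. \emph{We always assume that $\gcd(m,u)=1$.}

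Fix a prime element $\varpi_0$ of $E_0$, and let $L=E[g]$ with $g^u=\varpi_0$. This is a field of degree $n$. We embed it in $A$ and in $A^*=\mathrm{Mat}_n(F)$. Every construction below is made for both algebras. For $A^*$, the integers $m,m_0$ in the formulas are to be read as $n,n_0$, and we add a star when the two cases must be distinguished.

Let $B\supset C$ and $A_K$ be the centralizers of $E_0$, $E$ and $K$. We recall the following from \cite{Zi} and \cite[Section 2]{BH11}. There is a unique hereditary order $\fA$ normalized by $L^\times$. It is principal, and
\begin{equation}\label{d1}
d_1:=v_\fA(g)=f/\gcd(f,m).
\end{equation}
Its intersections $\fB,\fC,\fA_K$ with $B,C,A_K$ are the unique hereditary orders there which are normalized by $L^\times$, and their normalizers lie in $\fK_\fA$. The orders $\fC$ and $\fA_K$ are minimal, and $g$ generates their radicals. Moreover $\fB/\fP_\fB\cong\mathrm{Mat}_s(R)$, where
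\begin{itemize}
\item for $A$, the algebra $C$ is a division algebra, $\fB$ is maximal, $s=m_0$ divides $k$, and $R$ is a field of degree $n_0/m_0$ over $\kk_{E_0}$;
\item for $A^*$, we have $s=k$ and $R=\kk_{E_0}^u$.
\end{itemize}
In both cases $\Ad(g)$ has order $u$ on $R$, and its fixed ring $R_1$ is a field of degree $k/s$ over $\kk_{E_0}$. The fixed group of $\Ad(g)$ in $\GL_s(R)$ is isomorphic to $\GL_s(R_1)$, and it contains $\kk_E^\times$ as an elliptic maximal torus. Similarly, $\fC/\fP_\fC$ is a commutative cyclic \'etale algebra of degree $u$ over $\kk_E$, with generating automorphism $\Ad(g)$.

Every element of $\Gal(E/E_0)$ is induced by an element of $\fK_\fB$. For $A^*$, let $\Gal(L/E_0[g])$ act on $F^n\cong L$. For $A$, use the Skolem-Noether theorem, noting that $\fB$ is the only hereditary order of $B$ normalized by $E^\times$ because $C$ is a division algebra.

\subsection{Simple characters}

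The datum defines groups $H^1=1+\mathfrak{h}^1\subset J^1=1+\mathfrak{j}^1\subset J=U_\fB J^1$, where $J$ is the unit group of an order, and a simple character $\theta$ of $H^1$. The characters $\theta$ and $\theta^*$ are transfers of each other. We use the following known facts.

\begin{enumerate}[(S1)]
\item (\cite[Chapters 3, 5]{BK}, \cite{S1,S2}.) The normalizer of $\theta$ is $\bJ_\theta=\fK_\fB J^1$. The quotient $V=J^1/H^1\cong\mathfrak{j}^1/\mathfrak{h}^1$ is a bimodule over $\fB/\fP_\fB$. The commutator pairing defined by $\theta$ on $V$ is non-degenerate, and up to a sign convention it is
$$h(v,w)=\psi_F(\mathrm{trd}(\beta(vw-wv))).$$
There is a unique irreducible representation $\eta$ of $J^1$ containing $\theta$. Each element of $B^\times$ intertwines $\eta$ with multiplicity one. The extensions of $\eta$ to $J$ which are intertwined by $B^\times$, called $\beta$-extensions, form one orbit under twisting by $\omega\circ\Nrd_B$, for $\omega$ a tamely ramified character of $E_0^\times$.
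\item (\cite[Sections 5, 6]{BSS}.) The intersections $H^1_K,J^1_K,J_K$ with $A_K$ are the groups attached to $\beta$ and $\fA_K$ over $K$. The restriction $\theta_K$ of $\theta$ is a simple character, and $\theta_K^*$ is its transfer.
\item (\cite[Section 3]{S1}; see also \cite[Section 7]{BSS}, \cite[1.3]{BH18}.) Let $F'/F$ be unramified of degree prime to $f(E_0/F)$, and let $\psi_{F'}$ extend $\psi_F$. Then $\beta$ remains simple over $F'$, and its orders and lattices are obtained by extension of scalars. Restriction maps the simple characters over $F'$ onto those over $F$, and commutes with transfer. By their inductive definition, the simple characters of a stratum form a coset of a finite $p$-group of characters.
\item (\cite{SS19,Do}.) The map $JL$ preserves endo-classes.
\end{enumerate}

Throughout, $\kappa$ denotes a representation of $\bJ_\theta$ extending a $\beta$-extension. Such representations exist because $\bJ_\theta/J$ is cyclic, and they form one orbit under the twists in (S1).

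Put $\bJ=\langle g\rangle J$, $\bJ_K=\langle g\rangle J_K=\fK_\fC J^1_K$ and $\cX=gJ_K$. The reduced norm of $C$ induces a surjection
$$\nr:\bJ_K/J^1_K=\fK_\fC/U^1_\fC\longrightarrow E^\times/U_E^1.$$
By Hilbert's Theorem 90, every character of $\bJ_K/J^1_K$ factors through $\nr$. The set $\nr(\cX)$ consists of the classes of prime elements. An element of $gU_\fC$ has an Eisenstein characteristic polynomial over $E$, and hence
\begin{equation}\label{xu}
x^u\in(-1)^{u-1}\nr(x)J^1_K\quad\text{for all }x\in\cX.
\end{equation}

\subsection{Extended types}\label{sec types}

A tamely ramified character $\chi$ of $E^\times$ is \emph{regular} if its $\Gal(E/E_0)$-conjugates are distinct. This depends only on $\chi|_{\bmu_E}$. Such a character defines a cuspidal representation $\sigma_\chi$ of $\GL_s(R_1)$ \cite{Gr}. Its trace at $y$ is zero unless the characteristic polynomial of $y$ is a power of an irreducible polynomial. If the latter has degree $c$ and a root $z\in\kk_E$, and if $y$ has $l$ Jordan blocks with eigenvalue $z$, then
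\begin{equation}\label{green}
\tr\sigma_\chi(y)=(-1)^{s-1}\prod_{i=1}^{l-1}(1-Q^{ci})\sum_{i=0}^{c-1}\chi(z^{Q^i}),\qquad Q=\#R_1.
\end{equation}

For $x\in gJ$, the image of $x^u\varpi_0^{-1}$ in $J/J^1=\GL_s(R)$ is conjugate to an element $\bar x\in\GL_s(R_1)$, unique up to conjugacy. There is a unique representation $\tau_\chi$ of $\bJ/J^1$ which is irreducible on $J$ and satisfies
\begin{equation}\label{tau}
\tr\tau_\chi(x)=(-1)^{m_0-s}\chi((-1)^{u-1}\varpi_0)\tr\sigma_\chi(\bar x)\quad\text{for all }x\in gJ.
\end{equation}
For $A^*$, it is $\sigma_\chi^{\otimes u}$, with $g$ acting by a multiple of the cyclic shift. For $A$, this is Shintani descent \cite{Sh}, and $\tau_\chi|_J$ is the cuspidal representation whose Green parameter is $\chi$ composed with the norm $\kk_C^\times\to\kk_E^\times$ \cite{SZ08}. (Shintani's identity passes from the Frobenius to any generator of $\Gal(R/R_1)$ by Galois conjugation of character values.) Twisting $\tau_\chi$ by $\omega\circ\Nrd_B$ multiplies $\chi$ by $\omega\circ N_{E/E_0}$.

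Put $\Lambda=\kappa|_\bJ\otimes\tau_\chi$. In this notation, the classification by types reads as follows.
\begin{enumerate}[(T1)]
\item (\cite{S3,SS08}, \cite[Section 5]{MS}.) The representation $\pi(\kappa,\chi)=\mathrm{cInd}_\bJ^{G(F)}\Lambda$ is irreducible and supercuspidal, of parametric degree $n/u$ and torsion number $f$. Its $\theta$-isotypic subspace is $\mathrm{Ind}_\bJ^{\bJ_\theta}\Lambda$. Every supercuspidal representation of $G(F)$ is of this form for some datum.
\item (\cite[Sections 7.7, 8.5]{BK}, \cite[Section 5]{ScZ}.) The pair $(J^*,\Lambda^*|_{J^*})$ is a simple type. The discrete series representations containing it are unramified twists of each other, and exactly one of them, denoted by $\pi^*(\kappa^*,\chi)$, has $\theta^*$-isotypic subspace isomorphic to $\Lambda^*$. As $\chi$ varies, we obtain precisely the discrete series representations with the endo-class of $\theta^*$ and torsion number $f$.
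\end{enumerate}
Both representations depend only on the $\Gal(E/E_0)$-orbit of $\chi$.

\subsection{Characters}

In this subsection, $\pi$ is either $\pi(\kappa,\chi)$ or $\pi^*(\kappa^*,\chi)$.

\begin{lem}\label{isotypic}
Let $x\in\cX$ and $\nr(x)=z\varpi_0$, where $z\in\bmu_E$ generates $\kk_E$ over $\kk_{E_0}$. Then
$$\tr(x\,|\,\pi^\theta)=(-1)^{m_0-1}\tr\kappa(x)\sum_{\gamma\in\Gal(E/E_0)}\chi^\gamma(\nr x).$$
\end{lem}
\begin{proof}
By (\ref{xu}) we have $\bar x=(-1)^{u-1}z$. Formulas (\ref{green}) and (\ref{tau}) then give the stated expression for $\tr\Lambda(x)$, with the sum restricted to $\Gal(\kk_E/R_1)$. For $A^*$ this is the assertion. For $A$, the action on $R_1$ identifies $\bJ_\theta/\bJ$ with $\Gal(R_1/\kk_{E_0})$, and coset representatives can be chosen in $\fK_\fB$ normalizing $E$. Induction to $\bJ_\theta$ therefore supplies the remaining terms.
\end{proof}

\begin{lem}\label{mackey}
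Let $\mathcal{Y}$ be the set of elliptic regular elements whose reduced norm has valuation $f$.
\begin{enumerate}[(i)]
\item For $y\in\mathcal{Y}$ we have $\Theta_\pi(y)=\sum\tr\Lambda(z^{-1}yz)$, where the sum is over the finitely many cosets $z\bJ$ such that $z^{-1}yz\in gJ$.
\item A discrete series representation of $G^*(F)$ whose character agrees on $\mathcal{Y}^*$ with that of $\pi^*(\kappa^*,\chi)$ is isomorphic to $\pi^*(\kappa^*,\chi)$.
\end{enumerate}
\end{lem}
\begin{proof}
For $A$, part (i) is the Mackey formula \cite[(1.2.2)]{BH11}. Consider $A^*$, and drop the stars. After an unramified twist, $\varpi_F$ acts trivially in $\pi=\St_u(\sigma)$. Let $\varphi$ be the function equal to $\overline{\tr\Lambda}/\mathrm{vol}(J)$ on $gJ$ and to zero elsewhere. Then $\tr\pi'(\varphi)$ is the trace of $g$ on $\Hom_J(\Lambda,\pi')$. For $\pi'$ in the discrete series, (T2) gives
\begin{equation}\label{pseudo}
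\tr\pi'(\varphi)=\begin{cases}\omega(\varpi_F)^f&\text{if }\pi'\cong\pi\otimes\omega\circ\det\text{ with }\omega\text{ unramified},\\0&\text{otherwise}.\end{cases}
\end{equation}

Suppose that $\pi'$ is induced from an irreducible representation $\pi_1\otimes\pi_2$ of a maximal proper Levi subgroup. We claim that $\tr\pi'(\varphi)=0$. This is clear unless the supercuspidal supports of both $\pi_i$ consist of unramified twists of $\sigma$. In that case each $\pi_i$ is fixed by an unramified character of order $f$, so its character is supported where $f$ divides $v_F\circ\det$. All eigenvalues of an element of $gJ$ have valuation $f/n$. If such an element is conjugate to $(y_1,y_2)$, then $0<v_F(\det y_1)<f$. The formula for induced characters proves the claim.

Now view $\varphi$ on $G^*(F)/\varpi_F^{\mathbb{Z}}$. Let $\varphi_1$ be a pseudo-coefficient of $\pi$ on this group, multiplied by the characteristic function of $v_F\circ\det\equiv f\bmod n$. That function is $n^{-1}\sum\omega(\varpi_F)^{-f}\omega\circ\det$, summed over the unramified $\omega$ with $\omega^n=1$. Hence $\varphi_1$ and $(f/n)\varphi$ have the same traces on the discrete series and on properly induced representations, and so on all irreducible representations. By \cite{Ka}, they have the same regular orbital integrals.

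The regular orbital integrals of a pseudo-coefficient are $\overline{\Theta}_\pi$ on elliptic elements and zero elsewhere \cite{DKV,Ka,Ba2}. Since $[\bJ:\varpi_F^{\mathbb{Z}}J]=n/f$, we obtain (i). By the Weyl integration formula, $\tr\pi'(\varphi)$ depends only on $\Theta_{\pi'}|_{\mathcal{Y}}$. Then (ii) follows from (\ref{pseudo}), because $\pi$ has torsion number $f$.
\end{proof}

\section{The Jacquet-Langlands correspondence}

\subsection{Associated elements}

Let $\breve K$ be the completion of the maximal unramified extension of $K$. Since $L/K$ is totally ramified, $\breve L=L\otimes_K\breve K$ is a field. We identify $A_K\otimes_K\breve K$ with $A_K^*\otimes_K\breve K$ by an isomorphism which is the identity on $\breve L$ and is defined over a finite extension of $K$. The orders $\fA_K$ and $\fA_K^*$ then span the same order, namely the unique hereditary order normalized by $\breve L^\times$. By (S3), extension of scalars from $H^1_K\subset J_K$ and from $H^{1*}_K\subset J^*_K$ gives the same groups $\breve H^1\subset\breve J$. Modulo congruence subgroups, these are connected algebraic groups over $\bar\kk_K$, so Lang's theorem applies to them.

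There are two Frobenius automorphisms $\phi$ and $\phi^*$, with fixed algebras $A_K$ and $A_K^*$. They agree on $\breve L$. Hence, for some integer $a$,
\begin{equation}\label{frob}
\phi=\Ad(b)\phi^*\quad\text{with }b\in g^a\breve J.
\end{equation}

Using (S3), extend $\theta_K^*$ successively along a tower of finite unramified extensions exhausting the maximal one. All these characters are trivial on the congruence subgroup of one fixed level. They define a character $\breve\theta$ of $\breve H^1$, normalized by $\langle g\rangle\breve J$. By (S2) and (S3), its restriction to $H^1_K$ is $\theta_K$.

\begin{defn}\label{def assoc}
Elements $x\in\cX$ and $x^*\in\cX^*$ are \emph{associated} if they are conjugate under $\breve J$.
\end{defn}

Since $\langle g\rangle\breve J=\langle x\rangle\breve J$, it is equivalent to ask for conjugacy under $\langle g\rangle\breve J$. The notion is therefore independent of the identification chosen above. The map $\nr$ extends to $\langle g\rangle\breve J$, so associated elements have the same norm.

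\begin{lem}\label{lang}
\begin{enumerate}[(i)]
\item Every $x\in\cX$ is associated to some $x^*\in\cX^*$.
\item If $x\in gU_\fC$ and $x^*\in gU_{\fC^*}$ have the same reduced characteristic polynomial over $E$, then they are associated.
\item If $x$ and $x^*$ are associated, then
$$\int_{H^1_K}\Psi(xh)\theta(h)^{-1}dh=\int_{H^{1*}_K}\Psi(x^*h)\theta^*(h)^{-1}dh$$
for every continuous function $\Psi$ of the reduced characteristic polynomial over $K$.
\end{enumerate}
\end{lem}
\begin{proof}
We compute in the semi-direct product of $\langle g\rangle\breve J$ with $\langle\phi^*\rangle$.

(i) The element $x$ commutes with $b\phi^*$, hence with $x^{-a}b\phi^*\in\breve J\phi^*$. By Lang's theorem, the latter equals $y\phi^*y^{-1}$ for some $y\in\breve J$. Then $y^{-1}xy$ is fixed by $\phi^*$, and so it lies in $\cX^*$.

(ii) The common polynomial is Eisenstein over $\breve E=E\otimes_K\breve K$, so $x$ and $x^*$ are conjugate in $(C\otimes_K\breve K)^\times$. The order spanned by $\fC$ is the unique hereditary order normalized by $\breve E[x]^\times$, and likewise for $x^*$. The conjugating element therefore normalizes this order, and so lies in $\langle g\rangle\breve J$.

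(iii) Changing the identification by an element of $\breve J$ preserves $\breve H^1$, $\breve\theta$ and the form of (\ref{frob}). We may thus assume that $x=x^*$. Then $b$ commutes with $x$, so $b=x^ac$ with $c\in\breve J\cap\breve K[x]$. This intersection is the unit group of a $\phi^*$-stable order in the field $\breve K[x]$, so it is connected. By Lang's theorem, it contains an element $t$ with $c=t\phi^*(t)^{-1}$. After a further change of identification by $t$, we have $\phi=\Ad(x^a)\phi^*$.

We may assume that $\Psi$ depends only on the polynomial modulo a power of $\mathfrak{p}_K$, and we extend it by zero to polynomials over $\mathfrak{o}_{\breve K}$ modulo that power. Let $\mathcal{H}$ be the quotient of $\breve H^1$ by a sufficiently small congruence subgroup. Then $\Psi_1(y)=\Psi(y)\breve\theta(x^{-1}y)^{-1}$ is a function on $x\mathcal{H}$. It is invariant under conjugation by $\mathcal{H}$, because $x$ normalizes $\breve\theta$.

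For $\delta=\phi^*$ or $\delta=x^a\phi^*$, let $\mathcal{P}_\delta$ be the set of commuting pairs $(y,\delta')\in x\mathcal{H}\times\mathcal{H}\delta$. The group $\mathcal{H}$ acts on $\mathcal{P}_\delta$ by conjugation, and it is transitive on $\mathcal{H}\delta$ by Lang's theorem. Therefore
$$\sum_{(y,\delta')\in\mathcal{P}_\delta/\mathcal{H}}\frac{\Psi_1(y)}{\#\mathrm{Stab}(y,\delta')}=\frac{1}{\#\mathcal{H}^\delta}\sum_{y\in x\mathcal{H}^\delta}\Psi_1(y).$$
For the two choices of $\delta$, the right sides are the two integrals. The left sides are equal, since $(y,\delta')\mapsto(y,y^a\delta')$ is an $\mathcal{H}$-equivariant bijection from $\mathcal{P}_{\phi^*}$ to $\mathcal{P}_{x^a\phi^*}$.
\end{proof}

\subsection{A trace identity}

We call $x\in\cX$ \emph{minimal} if the class of $\nr(x)^e\varpi_F^{-1}$ generates $\kk_K$ over $\kk_F$. If $f=1$, then every $x$ is minimal. If $f>1$ and $q$ is small, then there may be no minimal element.

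\begin{prop}\label{minimal}
Let $x$ be minimal and associated to $x^*$. If $\pi^*$ is any discrete series representation of $G^*(F)$ and $\pi=JL(\pi^*)$, then
$$(-1)^m\tr(x\,|\,\pi^\theta)=(-1)^n\tr(x^*\,|\,(\pi^*)^{\theta^*}).$$
\end{prop}
\begin{proof}
By (\ref{xu}), we have $x^{ue}\varpi_F^{-1}\in zJ^1_K$, where $z\in\bmu_K$ and $F[z]=K$. For $y\in xH^1$, let $z_y$ be the prime-to-$p$ part of the element $y^{ue}\varpi_F^{-1}$ of the profinite group $J$. It lies in $zH^1$, so it is $H^1$-conjugate to $z$ by the Schur-Zassenhaus theorem. Moreover $z_y=z$ if and only if $y\in xH^1_K$. Thus $y\mapsto z_y$ is an $H^1$-equivariant map from $xH^1$ onto $H^1/H^1_K$, with fiber $xH^1_K$.

The same holds modulo each congruence subgroup, since $z$ has order prime to $p$. Hence a continuous function on $xH^1$ which is invariant under $H^1$-conjugation has the same average over $xH^1$ as over $xH_K^1$. This argument also applies to $x^*$. By Lemma \ref{lang}(iii), the measures $\theta(h)^{-1}dh$ on $xH^1$ and $\theta^*(h)^{-1}dh$ on $x^*H^{1*}$ therefore have the same image under the reduced characteristic polynomial over $F$.

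An element $y\in xH^1_K$ has an Eisenstein polynomial over $K$, and $z\in F[y]$. So $F[y]$ is a field of degree $n$. It follows that almost all elements of $xH^1$ are elliptic regular, and likewise for $x^*H^{1*}$. Characters are locally integrable (see \cite{Le} for positive characteristic), and
$$\tr(x\,|\,\pi^\theta)=\int_{H^1}\Theta_\pi(xh)\theta(h)^{-1}dh.$$
The assertion now follows from (\ref{JL}).
\end{proof}

\subsection{Regularized traces}\label{sec reg}

We recall two families of representations from \cite[Sections 2--4]{Ge}, both defined for every $p$.
\begin{itemize}
\item For a finite vector space $W$, the Heisenberg representation of $W\oplus W^\vee$ extends to the semi-direct product with $\GL(W)$, with trace $\#W^x$ at $x\in\GL(W)$.
\item For a skew-hermitian space $W$ over $\mathbb{F}_{Q^2}$, the Heisenberg representation of $W$ extends to the semi-direct product with $\mathrm{U}(W)$, with trace $(-1)^{\dim W}(-Q)^{\dim W^x}$ at $x\in\mathrm{U}(W)$.
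\end{itemize}
We call these G\'erardin's representations. For odd $p$, the Weil representation of the ambient symplectic group restricts to their twist by the quadratic character of the determinant. The determinant takes values in the multiplicative group in the first case, and in the norm-one group in the second.

\begin{lem}\label{rigid}
Let $\mathbf{H}_1,\mathbf{H}_2$ be central extensions of a finite $\mathbb{F}_p$-space $W$ by $\mathbb{C}^\times$ with the same commutator pairing. Suppose that a group $\mathcal{G}$ acts on both, trivially on $\mathbb{C}^\times$ and in the same way on $W$. Suppose also that $\mathcal{G}$ has a central subgroup $\Gamma$, acting through a finite group of order prime to $p$, with $W^\Gamma=0$. Then there is a unique $\mathcal{G}$-equivariant isomorphism of extensions $\mathbf{H}_1\to\mathbf{H}_2$.
\end{lem}
\begin{proof}
Isomorphisms of extensions exist because $\mathbb{C}^\times$ is divisible. They form a torsor under $\Hom(W,\mathbb{C}^\times)$. By coprimality and $W^\Gamma=0$, exactly one of them is fixed by $\Gamma$. By uniqueness, it is fixed by $\mathcal{G}$.
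\end{proof}

As a bimodule over $\kk_K$, we have $V=\bigoplus_{j\in\mathbb{Z}/f}V_j$, where $vz=z^{q^j}v$ for $v\in V_j$ and $z\in\kk_K$. Here $V_0=J^1_K/H^1_K$. Put $V'=\bigoplus_{j\neq0}V_j$, viewed as a left $\kk_K$-space.

By (S1), we have $h(zv,w)=h(v,wz)$ and $h(vz,w)=h(v,zw)$. Thus $V_j$ pairs only with $V_{-j}$. If $f$ is even, then $h$ comes from a skew-hermitian form on $V_{f/2}$. The group $\bJ_K$ acts $\kk_K$-linearly, so it acts on $V'$ through
$$\prod_{0<j<f/2}\GL(V_j)\times\mathrm{U}(V_{f/2}),$$
where the last factor is omitted for odd $f$. Let $\Omega'$ be the tensor product of G\'erardin's representations of these factors. For $x\in\bJ_K$, let $a(x)$ be the $\kk_K$-dimension of the fixed space of $x$ in $V'$. Then $fa(x)$ is even, and
\begin{equation}\label{omega}
\tr\Omega'(x)=(-1)^{\dim V'}(-1)^{a(x)}q^{fa(x)/2}.
\end{equation}
We define the regularized trace by
\begin{equation}\label{regtrace}
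\tr^\natural\kappa(x)=(-1)^{a(x)}q^{-fa(x)/2}\tr\kappa(x).
\end{equation}
If $x$ is minimal, then $x^{ue}$ acts on $V_j$ by the scalar $z^{1-q^j}$, with $z$ as in the proof of Proposition \ref{minimal}. In that case $a(x)=0$, and the regularized trace is the trace.

\begin{lem}\label{core}
The Heisenberg representation $\eta_K$ of $\theta_K$ has an extension $\kappa_K$ to $\bJ_K$ such that $\tr^\natural\kappa(x)=(-1)^{\dim V'}\tr\kappa_K(x)$ for all $x\in\bJ_K$. The element $\varpi_F$ acts by the same scalar in $\kappa$ and $\kappa_K$.
\end{lem}
\begin{proof}
Push out $J^1$ along $\theta$ to obtain a central extension of $V$ by $\mathbb{C}^\times$. The inverse images of $V_0$ and $V'$ commute, so $\eta=\eta_K\otimes\eta'$. Apply Lemma \ref{rigid} to $V'$, with $\mathcal{G}=\bJ_K$ and $\Gamma=\bmu_K$. It realizes $\Omega'$ on the space of $\eta'$, in such a way that $\Omega'(x)$ implements conjugation by $x$. Then $\kappa(x)(1\otimes\Omega'(x))^{-1}$ commutes with $\eta'$, so it has the form $\kappa_K(x)\otimes1$. Since $\Omega'$ is trivial on $J^1_K$ and on $\varpi_F$, the assertions follow from (\ref{omega}).
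\end{proof}

\subsection{The rectifying character}

\begin{proof}[Proof of Theorem \ref{thm A}(i)]
By (S2), the objects $\beta$, $\theta_K$ and $E$ form a datum over $K$ for the algebra $A_K$. Its invariants $k$ and $f$ are both 1. Its representations $\Lambda$ are exactly the extensions of $\eta_K$ to $\bJ_K$, and all elements of $\cX$ are minimal for it.

By (T1), there is a supercuspidal representation of $A_K^\times$ with $\theta_K$-isotypic subspace $\kappa_K$. The correspondence over $K$ preserves the endo-class by (S4), and it preserves the torsion number because it commutes with twists. By (T2), the corresponding representation of $(A_K^*)^\times$ has $\theta_K^*$-isotypic subspace $\kappa_K^*\otimes\nu_1\circ\nr$ for some tamely ramified character $\nu_1$ of $E^\times$. Proposition \ref{minimal} over $K$ gives
$$\tr\kappa_K(x)=\pm\,\nu_1(\nr x)\tr\kappa^*_K(x^*)$$
for all associated $x,x^*$, with a constant sign. By Lemma \ref{core}, relation (\ref{def nu}) holds for $\nu=\nu_1^{-1}$ or for $\nu=\nu_1^{-1}(-1)^{v_E}$.

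Since $\eta_K$ is irreducible, $\tr\kappa_K$ does not vanish identically on any coset of $J^1_K$. So (\ref{def nu}) determines $\nu$ on all prime elements, and these generate $E^\times$.
\end{proof}

\begin{rmk}\label{order}
Suppose that $\varpi_F$ acts trivially in $\kappa$ and $\kappa^*$. Comparing central characters over $K$, we find $\nu_1(\varpi_F)^u=1$. Hence $\nu(\varpi_F)^{2u}=1$.
\end{rmk}

To prove Theorem \ref{thm A}(ii), it is enough to show that, for every regular $\chi$,
\begin{equation}\label{goal}
\chi\nu^{-1}\text{ is regular}\quad\text{and}\quad JL(\pi^*(\kappa^*,\chi\nu^{-1}))=\pi(\kappa,\chi).
\end{equation}
Indeed, multiplication by $\nu^{-1}$ then permutes the finitely many regular characters of $\bmu_E$.

\begin{prop}\label{large}
Statement (\ref{goal}) holds if $q^f-1>2n^2q^{f/2}$.
\end{prop}
\begin{proof}
By (S4) and (T2), we have $\pi(\kappa,\chi)=JL(\pi^*(\kappa^*,\chi_1))$ for some regular $\chi_1$. Consider the function
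$$z\longmapsto\sum_\gamma\chi^\gamma(z\varpi_0)-\sum_\gamma(\nu\chi_1^\gamma)(z\varpi_0)$$
on $\bmu_E$. For each $z$, choose $x\in\cX$ with $\nr(x)=z\varpi_0$ and $\tr\kappa(x)\neq0$. If $x$ is minimal, then Lemma \ref{isotypic}, Proposition \ref{minimal} and (\ref{def nu}) show that the function vanishes at $z$. If $x$ is not minimal, then $z^e\varpi_0^e\varpi_F^{-1}$ reduces into a proper subfield of $\kk_K$, and this happens for at most $efq^{f/2}\leq nq^{f/2}$ values of $z$.

A non-zero combination of at most $2k$ characters of a cyclic group cannot vanish at $2k$ consecutive powers of a generator, by the Vandermonde determinant. If our function were non-zero, it would thus be non-zero at $(q^f-1)/2k>nq^{f/2}$ points or more. So it is zero. The characters $\chi^\gamma$ are distinct on $\bmu_E$, and so are the $\nu\chi_1^\gamma$. Comparing characters and coefficients, we find $\gamma$ such that $\chi$ and $\nu\chi_1^\gamma$ agree on $\bmu_E$ and at $\varpi_0$. This gives (\ref{goal}).
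\end{proof}

\subsection{Change of residue field}

\begin{proof}[Proof of Theorem \ref{thm A}(ii)]
Statement (\ref{goal}) is compatible with unramified twists of $\kappa$, of $\kappa^*$ and of $\chi$. We may therefore assume that $\varpi_F$ acts trivially in $\kappa$ and $\kappa^*$, and that $\chi$ has finite order. All traces below are then algebraic integers.

Let $\ell$ be a sufficiently large prime, $F_\ell/F$ the unramified extension of degree $\ell$, and $\varsigma$ a generator of its Galois group. A subscript $\ell$ denotes an object over $F_\ell$. The integers $m,u,k,e,f$ do not change under this extension. Since $q^\ell\equiv q\bmod\ell$, the profinite group $\bJ_{\theta,\ell}/\varpi_F^{\mathbb{Z}}$ has order prime to $\ell$. Congruences are taken modulo a fixed prime above $\ell$. We repeatedly use the fact that the sum of a $\varsigma$-invariant integral function over a finite set is congruent to its sum over the fixed points.

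\emph{Step 1: the simple characters.} Take the additive character $\psi_F\circ(\ell^{-1}\tr_{F_\ell/F})$, which extends $\psi_F$ and is $\varsigma$-invariant. By (S3), the number of simple characters over $F_\ell$ extending $\theta$ is a power of $p$. So one of them, $\theta_\ell$, is $\varsigma$-invariant. Its transfer $\theta^*_\ell$ is $\varsigma$-invariant and extends $\theta^*$.

Every tamely ramified character of $E^\times$ has a unique $\varsigma$-invariant tamely ramified extension to $E_\ell^\times$, since $\ell$ is prime to $\#\bmu_{E_\ell}$. The extension is regular if and only if the character is. The same extension property holds for $E_0$. Let $\chi_\ell$ be the extension of $\chi$.

\emph{Step 2: there is a $\varsigma$-invariant $\kappa_\ell$, trivial on $\varpi_F$, with $\tr\kappa_\ell\equiv\tr\kappa$ on $\bJ_\theta$.} The possible $\kappa_\ell$ trivial on $\varpi_F$ form one orbit under a finite group of order prime to $\ell$. So one of them, $\kappa'_\ell$, is $\varsigma$-invariant. By the Glauberman correspondence \cite{Gl}, there is an irreducible representation $\kappa'$ of $\bJ_\theta/\varpi_F^{\mathbb{Z}}$ such that the restriction of $\kappa'_\ell$ is $\pm\kappa'$ plus $\ell$ times a virtual representation.

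Restricting to $H^1$, we see that $\kappa'$ contains $\theta$. So $\dim\kappa'$ is bounded independently of $\ell$. We also have
$$\pm\dim\kappa'\equiv\dim\eta_\ell=(\dim\eta)^\ell\equiv\dim\eta.$$
For large $\ell$, the sign is therefore $+$ and $\kappa'$ extends $\eta$.

For $y\in B^\times$, the average of $\tr\kappa'_\ell\cdot\overline{\tr(\kappa'_\ell)^y}$ over $J_\ell\cap J_\ell^y$ equals 1 by (S1). It is congruent to the average of $\tr\kappa'\cdot\overline{\tr(\kappa')^y}$ over the fixed group $J\cap J^y$. The latter is thus non-zero, which means that $y$ intertwines $\kappa'|_J$. Hence $\kappa'|_J$ is a $\beta$-extension, and $\kappa=\kappa'\otimes\omega\circ\Nrd_B$ for a tamely ramified character $\omega$ of $E_0^\times$. We obtain $\kappa_\ell$ by twisting $\kappa'_\ell$ with the invariant extension of $\omega$. The same argument gives $\kappa^*_\ell$.

\emph{Step 3: the rectifying characters.} Let $\nu_\ell$ be the character attached to $\kappa_\ell$ and $\kappa_\ell^*$ by part (i). It is $\varsigma$-invariant by uniqueness. Elements $x,x^*$ which are associated over $F$ remain associated over $F_\ell$, and $a(x)$, $a(x^*)$ do not change. By Step 2, the regularized traces at these elements over $F$ and over $F_\ell$ are congruent.

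For each class of prime elements in $E^\times/U^1_E$, fix one associated pair with this norm and with $\tr\kappa(x)\neq0$, independently of $\ell$. For large $\ell$, relation (\ref{def nu}) at these pairs gives $\nu_\ell\equiv\nu$ on $E^\times$. By Remark \ref{order}, both $\nu$ and $\nu_\ell|_{E^\times}$ have order dividing $2n(q^f-1)$, so they are equal. Thus $\chi_\ell\nu_\ell^{-1}$ is the invariant extension of $\chi\nu^{-1}$.

Proposition \ref{large} applies over $F_\ell$. It shows that $\chi_\ell\nu_\ell^{-1}$, and hence $\chi\nu^{-1}$, is regular. It also shows that $\pi_\ell=\pi(\kappa_\ell,\chi_\ell)$ corresponds to $\pi^*_\ell=\pi^*(\kappa_\ell^*,\chi_\ell\nu_\ell^{-1})$.

\emph{Step 4: the characters.} Put $\pi=\pi(\kappa,\chi)$ and $\pi^*=\pi^*(\kappa^*,\chi\nu^{-1})$. By Step 2, (\ref{green}) and (\ref{tau}), the function $\tr\Lambda_\ell$ on $gJ_\ell$ is $\varsigma$-invariant, and it is congruent to $\tr\Lambda$ on $gJ$.

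If a coset $z\bJ_\ell$ in $G(F_\ell)$ is fixed by $\varsigma$, then the cocycle $z^{-1}\varsigma(z)$ lies in $J_\ell$. This group has order prime to $\ell$, so the coset meets $G(F)$. Hence the fixed points of $\varsigma$ on $G(F_\ell)/\bJ_\ell$ form the set $G(F)/\bJ$.

An element $y\in\mathcal{Y}$ remains elliptic over $F_\ell$, so Lemma \ref{mackey}(i) gives $\Theta_{\pi_\ell}(y)\equiv\Theta_\pi(y)$. The same holds for $\pi^*$. By (\ref{JL}) over $F_\ell$, the algebraic integer
$$\Theta_\pi(y)-(-1)^{n-m}\Theta_{\pi^*}(y^*)$$
lies in a prime above every large $\ell$. It is therefore zero. By Lemma \ref{mackey}(ii), we have $JL^{-1}(\pi)\cong\pi^*$, which proves (\ref{goal}).
\end{proof}

\subsection{Supercuspidal support}

It remains to find $\sigma$ such that $\pi^*(\kappa^*,\chi)=\St_u(\sigma)$. We work in $G^*(F)$, drop the stars, and twist so that $\pi=\St_u(\sigma)$ is unitary.

The decomposition $F^n\cong L=\bigoplus_{i=0}^{u-1}Eg^i$ defines a Levi subgroup $\mathsf{M}=\mathrm{Aut}_F(E)^u$. Let $\mathsf{P}=\mathsf{MN}$ be the block triangular parabolic subgroup adapted to $\fB$ as in \cite[7.1]{BK}. Let $W$ be the space of $(J\cap\mathsf{N})$-fixed vectors in $\Lambda$, and $\mathrm{pr}$ the projection onto $W$ given by averaging. By \cite[7.2]{BK}, we have $J\cap\mathsf{M}=J_0^u$ and $W\cong X^{\otimes u}$ for a maximal simple type $(J_0,X)$. Moreover $J_{\mathsf{P}}=(J\cap\mathsf{P})H^1$, acting on $W$, is a cover of $(J_0^u,X^{\otimes u})$ \cite[Section 1]{BK99}.

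The representation $\sigma$ contains $X$ with multiplicity one. Its extended maximal simple type is given by the unitary operator $T=\sigma(\varpi_0)|_X$, which $X$ determines up to a scalar of absolute value 1. Let $\epsilon_X$ be the sign by which $-1$ acts on $X$, and put
$$S_T(v_1\otimes\cdots\otimes v_u)=Tv_u\otimes v_1\otimes\cdots\otimes v_{u-1}.$$

\begin{prop}\label{support}
The endomorphism $\mathrm{pr}\circ\Lambda(g)^{-1}\circ S_T$ of $W$ is a positive multiple of $(-\epsilon_X)^{u-1}$. This condition determines $T$, and hence $\sigma$.
\end{prop}
\begin{proof}
The Jacquet module of $\pi$ gives an $\mathsf{N}$-invariant map $r:\pi\to\sigma^{\otimes u}$, which is $\mathsf{M}$-equivariant up to a positive character. The group of block monomial matrices $w$ with entries in $\varpi_0^{\mathbb{Z}}$ acts naturally on $\sigma^{\otimes u}$ and preserves $X^{\otimes u}=W$. We write $S(w)$ for this action, so that $S(g)=S_T$. By multiplicity one, there are scalars $c(w)$ with
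$$r(\pi(w)^{-1}S(w)v)=c(w)v\quad\text{for all }v\in W.$$
We have $c(1)\neq0$ by the cover property \cite[7.9]{BK98}. Since $r\circ\mathrm{pr}=r$, the endomorphism in question is $c(g)/c(1)$. If $w'$ is diagonal, then $c(ww')$ is a positive multiple of $c(w)$. Now $g$ is a product of $u-1$ simple transpositions and a diagonal matrix. It therefore suffices to prove that
\begin{equation}\label{rank one}
c(wt)\in-\epsilon_X\,c(w)\,\mathbb{R}_{>0}
\end{equation}
for each permutation $w$ with $c(w)\neq0$ and each simple transposition $t$.

Let $G_t\cong\GL_{2n/u}(F)$ be the diagonal block containing $t$. Order its two factors so that $\mathsf{P}_t=\mathsf{P}\cap G_t$ is upper triangular, and write $n^{\pm}(y)$ for its upper and lower block unipotent matrices. For $v\in W$ and $x\in G_t$, put
$$\Psi(x)=r(\pi(x)\pi(w)^{-1}S(w)v).$$
Then $\Psi(1)=c(w)v$ and $\Psi(t)=c(wt)S(t)v$. Up to a positive twist, and apart from the other $u-2$ tensor factors, $\Psi$ lies in the subrepresentation $\St_2(\sigma)$ of $\sigma|\det|^{1/2}\times\sigma|\det|^{-1/2}$. This subrepresentation is the kernel of the standard intertwining integral, which converges absolutely. So $\int\Psi(n^-(y))dy=0$.

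The group $w^{-1}J_{\mathsf{P}}w\cap G_t$ has the form $n^-(\mathfrak{b})J_0^2n^+(\mathfrak{a})$ for some lattices $\mathfrak{a},\mathfrak{b}$, and it carries a cover of $X\otimes X$ \cite[8.5]{BK98}. This cover has multiplicity two in the induced representation, as one sees on the Jacquet module. Each of the disjoint sets $\mathsf{P}_tn^-(\mathfrak{b})$ and $\mathsf{P}_t\,t\,n^+(\mathfrak{a})$ supports one copy. Hence $\Psi$ is supported on their union. Using
$$n^-(y)=\begin{pmatrix}-y^{-1}&1\\0&y\end{pmatrix}t\,n^+(y^{-1}),$$
we obtain, for some positive function $\delta$,
$$0=\mathrm{vol}(\mathfrak{b})c(w)v+\epsilon_Xc(wt)\int_{y^{-1}\in\mathfrak{a}}\delta(y)\,(\sigma(y)^{-1}\otimes\sigma(y))S(t)v\,dy.$$
Project orthogonally onto $W$ and take the trace in $v$. If $Z_y$ is the compression of $\sigma(y)$ to $X$, then the integrand has trace $\delta(y)(\dim X)^{u-2}\tr(Z_y^\dagger Z_y)\geq0$, where $\dagger$ denotes the adjoint. This proves (\ref{rank one}).
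\end{proof}

\section{Finite symplectic modules}\label{sec modules}

\subsection{Admissible characters}

From now on, $(E/F,\xi)$ is an admissible pair of degree $n/u$, with $\gcd(m,u)=1$. This means that $E/F$ is tamely ramified, that $\xi$ does not factor through the norm to a proper subextension, and that $\xi|_{U_E^1}$ factors through $N_{E/E'}$ only if $E/E'$ is unramified.

The Howe factorization of $\xi$ gives fields $E\supseteq E_0\supsetneq\cdots\supsetneq E_{t+1}=F$ and jumps $a_0<\cdots<a_t$, measured as levels on $E^\times$. It also gives a datum such that $\theta=\xi\circ\Nrd_C$ on $U^1_\fC$, and every essentially tame endo-class arises in this way (see \cite[Section 3]{Tam}, \cite[Section 9]{SS19}). Let $A_i$ be the centralizer of $E_i$, and let $\mathrm{gr}^r$ refer to the filtration by the powers of $\fP_\fA$. Then
\begin{equation}\label{coarse}
V\cong\bigoplus_{i=0}^t\mathrm{gr}^{r_i}A_{i+1}/\mathrm{gr}^{r_i}A_i,\qquad r_i=ua_id_1/2,
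\end{equation}
where a term is zero if $r_i$ is not an integer. The group $E^\times$ acts on $V$ through a finite group of order prime to $p$, and it has no non-zero fixed vector.

We define a representation $\Omega$ of $\fK_\fC$ through its action on $V$. For odd $p$, it is the Weil representation. For $p=2$, the centralizer of $E^\times$ in $\mathrm{Sp}(V)$ is a product of general linear and unitary groups, and we take the tensor product of G\'erardin's representations. In that case
\begin{equation}\label{dyadic}
\tr\Omega(x)=(-1)^l(\#V^x)^{1/2},
\end{equation}
where $l$ is the length of $V/V^x$ as an $\mathbb{F}_2[E^\times]$-module.

Lemma \ref{rigid} realizes $\Omega$ on the space of $\eta$. Hence
$$\kappa|_{\fK_\fC}=\Omega\otimes\xi_\kappa\circ\Nrd_C$$
for a unique character $\xi_\kappa$ of $E^\times$, which agrees with $\xi$ on $U^1_E$. It is invariant under $\Gal(E/E_0)$, by the last paragraph of Section \ref{sec emb}. So $\xi\xi_\kappa^{-1}$ is regular, and we put
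$${}_D\Pi_\xi=\pi(\kappa,\xi\xi_\kappa^{-1}),\qquad{}_F\Pi_\xi=\pi^*(\kappa^*,\xi\xi_{\kappa^*}^{-1}).$$
These do not depend on the choices of $\kappa$ and $\kappa^*$.

For $u=1$, we recover the parametrization of \cite[4.3]{BH11}. Indeed, $\kappa$ is there chosen trivial on $\varpi_F$ and with determinant of $p$-power order. As $\det\Omega$ has $p$-power order, $\xi_\kappa$ is then the wild component of $\xi$ used in \emph{loc.\ cit.}

By Theorem \ref{thm A}, we have
\begin{equation}\label{rectifier}
JL({}_F\Pi_\xi)={}_D\Pi_{\xi\cdot{}_D\nu_\xi},\quad\text{where }{}_D\nu_\xi=\nu\,\xi_\kappa\,\xi_{\kappa^*}^{-1}.
\end{equation}
We call the tamely ramified character ${}_D\nu_\xi$ the \emph{rectifier} of $\xi$.

\subsection{Decomposition by roots}

A root $\alpha\in\Phi$ is an ordered pair of distinct $F$-embeddings of $E$ into a separable closure, and $-\alpha$ is the reversed pair. We represent each $\Gamma_F$-orbit $[\alpha]$ by a pair $(1,\iota)$, and put $\alpha(y)=y/\iota(y)$ for $y\in E^\times$. The field $E_\alpha=E\cdot\iota(E)$ is unramified over $E$. Let $\kk_\alpha$ be its residue field. Define $j(\alpha)\in\mathbb{Z}/f$ by $\iota(z)=z^{q^{j(\alpha)}}$ for $z\in\bmu_E$.

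The root $\alpha$ is \emph{symmetric} if $-\alpha\in[\alpha]$. In that case $E_\alpha$ has an involution $y\mapsto\bar y$ exchanging the two embeddings, with fixed field $E_{\pm\alpha}$. If moreover $j(\alpha)\neq0$, then $j(\alpha)=f/2$ and the involution is non-trivial on $\kk_K$. It follows that $E_\alpha/E_{\pm\alpha}$ is unramified and $[\kk_\alpha:\kk_K]$ is odd.

Let $\Phi^\circ$ be the set of roots which are non-trivial on $E_0^\times$. For $\alpha\in\Phi^\circ$, put $a_\alpha=a_i$, where $\alpha$ is trivial on $E_{i+1}^\times$ but not on $E_i^\times$.

\begin{prop}\label{roots}
We have $V=\bigoplus V_\alpha$, where the sum is over the orbits $[\alpha]\subset\Phi^\circ$ such that
\begin{equation}\label{occurs}
j(\alpha)/d_1\equiv ua_\alpha/2\mod\mathbb{Z}.
\end{equation}
Each $V_\alpha$ lies in $V_{j(\alpha)}$ and is a $\kk_\alpha$-space. If $x\in gU_\fC$ and $y=\Nrd_C(x)$, then $V_\alpha\cong\kk_\alpha[Z]/(Z^u-\alpha(y))$, with $x$ acting as $Z$. The same holds for $V^*$, with $d_1=1$.
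\end{prop}
\begin{proof}
The algebra $A$ is free of rank $u^2$ over $E\otimes_FE$. So $A=C\oplus\bigoplus_{[\alpha]}A_\alpha$, where $A_\alpha$ has dimension $u^2$ over $E_\alpha$. This decomposition is compatible with the filtration, because $E/F$ is tamely ramified.

Choose $w\in A^\times$ inducing the Frobenius automorphism of $K$. Since the minimal orders of $A_K$ are conjugate, we may assume that $w$ normalizes $\fA_K$. It then normalizes $\fA$, which is the only hereditary order normalized by $\fK_{\fA_K}$. We have $A=\bigoplus_jA_Kw^j$ and $A_\alpha\subset A_Kw^{j(\alpha)}$. The graded pieces of $A_Kw^j$ lie in degrees congruent to $jv_\fA(w)$ modulo $d_1$. Since $\mathrm{gr}^1A\neq0$, the integer $v_\fA(w)$ is prime to $d_1$.

Multiplication by $g$ shifts degrees by $d_1$, and $g^u$ is a prime element of $E_\alpha$. Hence $\mathrm{gr}^rA_\alpha$ has dimension $u$ over $\kk_\alpha$ if $r\equiv j(\alpha)v_\fA(w)\bmod d_1$, and is zero otherwise. As $2r_i\equiv0\bmod d_1$, this condition for $r=r_i$ is equivalent to $r_i\equiv j(\alpha)\bmod d_1$. Together with (\ref{coarse}), this gives (\ref{occurs}).

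Extend scalars from $\kk_\alpha$ to an algebraic closure. Left multiplication by the $u$ primitive idempotents of $\fC/\fP_\fC$ then splits $V_\alpha$ into $u$ subspaces, which $\Ad(x)$ permutes cyclically. They are therefore lines. By (\ref{xu}), $\Ad(x)^u$ is the scalar $\alpha(y)$. This gives the module structure.
\end{proof}

Let $\Sigma$ be the set of roots occurring in exactly one of $V$ and $V^*$. By (\ref{occurs}), a root $\alpha\in\Phi^\circ$ lies in $\Sigma$ if and only if
\begin{equation}\label{Sigma}
\begin{cases}j(\alpha)/d_1\notin\mathbb{Z}&\text{when }ua_\alpha\text{ is even},\\ j(\alpha)/d_1\in\frac12+\mathbb{Z}&\text{when }ua_\alpha\text{ is odd}.\end{cases}
\end{equation}
In particular, $\Sigma=-\Sigma$ and $j(\alpha)\neq0$ on $\Sigma$. We write $\Sigma/\pm$ for the set of orbits of $\Gamma_F\times\{\pm1\}$ on $\Sigma$.

\subsection{Values of rectifiers}

Suppose that $j(\alpha)\neq0$. For odd $p$, let $\sgn_\alpha$ be the non-trivial quadratic character of $\kk_\alpha^\times$ if $\alpha$ is asymmetric, and of $\{z\in\kk_\alpha:z\bar z=1\}$ if $\alpha$ is symmetric. For $p=2$, put $\sgn_\alpha=1$.

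\begin{prop}\label{values}
For every prime element $y$ of $E$,
$${}_D\nu_\xi(y)=(-1)^{mu(e-1)}\prod_{\alpha\in\Sigma/\pm}\sgn_\alpha\bigl((-1)^{u-1}\alpha(y)\bigr).$$
\end{prop}
\begin{proof}
Choose $x\in gU_\fC$ and $x^*\in gU_{\fC^*}$ with characteristic polynomial $Z^u+(-1)^uy$ over $E$. They have reduced norm $y$, and they are associated by Lemma \ref{lang}(ii). Let $\Omega_0$ be the tensor factor of $\Omega$ coming from $V_0$. We claim that
\begin{equation}\label{trace tame}
\tr^\natural\kappa(x)=\xi_\kappa(y)\,\tr\Omega_0(x)\,(-1)^{\dim V'}\prod_\alpha\sgn_\alpha\bigl((-1)^{u-1}\alpha(y)\bigr),
\end{equation}
where $\alpha$ runs over the orbits occurring in $V'$, up to sign.

Suppose that $p$ is odd. The other factor of $\Omega$ is $\Omega'$, twisted by the quadratic characters of the determinants on $V_j$ for $0<j\leq f/2$. By Proposition \ref{roots}, the $\kk_K$-determinant of $x$ on $V_\alpha$ is
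$$c_\alpha=N_{\kk_\alpha/\kk_K}\bigl((-1)^{u-1}\alpha(y)\bigr).$$
The norm is surjective on multiplicative groups, and for symmetric $\alpha$ also on norm-one groups. So it carries quadratic characters to quadratic characters. An asymmetric pair $\pm\alpha$ inside $V_{f/2}$ contributes the determinant $c_\alpha/\bar c_\alpha$, which is a square in the norm-one group exactly when $c_\alpha$ is a square in $\kk_K^\times$. With (\ref{omega}), this proves (\ref{trace tame}).

Suppose that $p=2$. We must check that (\ref{dyadic}), applied to $V'$, has the same sign as (\ref{omega}). An asymmetric pair contributes an even number to both exponents. For symmetric $\alpha$, the field $\kk_\alpha$ is generated over $\mathbb{F}_2$ by $\alpha(E^\times)$, so it is a simple module, and it has odd dimension over $\kk_K$. The signs therefore agree.

The same roots with $j(\alpha)=0$ occur in $V$ and $V^*$, and they satisfy $\alpha(y)\neq1$ in $\kk_\alpha$. So $(V_0,x)$ and $(V_0^*,x^*)$ are isomorphic modules without non-zero fixed vectors. For odd $p$, the value $\tr\Omega_0(x)$ is then the Legendre symbol of $(-1)^{\dim V_0/2}\det(x-1\,|\,V_0)$, computed over $\mathbb{F}_p$ \cite{GH}. For $p=2$, it is given by (\ref{dyadic}). In both cases $\tr\Omega_0(x)=\tr\Omega_0^*(x^*)\neq0$.

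Substituting (\ref{trace tame}) and its analogue for $A^*$ into (\ref{def nu}), we obtain the asserted formula with the sign $(-1)^c$ in front, where
$$c=m+m_0+n+n_0+\dim V'+\dim V'^*.$$
Only the parts with $j=f/2$ affect the parity of the two dimensions, and each orbit contributes $u[E_\alpha:E]$. If $u$ is even, then $m,m_0$ are odd and $n,n_0$ are even, so $c$ is even.

Let $u$ be odd. If $f$ is even, then by (\ref{d1}) and (\ref{Sigma}) a root of $\Phi^\circ$ with $j(\alpha)=f/2$ lies in $\Sigma$ exactly when $m$ is odd. The degrees $[E_\alpha:E]$ of these orbits add up to $e$ if $k$ is odd, and to $e-1$ if $k$ is even. There are three cases.
\begin{itemize}
\item If $m$ is even, then $n$ is even and $m_0\equiv n_0\bmod2$, so $c$ is even.
\item If $m$ and $f$ are odd, then $k$ is odd and $c\equiv ef+k\equiv e-1$.
\item If $m$ is odd and $f$ is even, then $c\equiv k+(e+k-1)\equiv e-1$.
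\end{itemize}
In all cases $c\equiv mu(e-1)\bmod2$.
\end{proof}

\section{Zeta-data}

\subsection{Zeta-data associated to admissible characters}

Following \cite[Section 2.5]{LS} and \cite{Tam}, a set of \emph{$\zeta$-data} is a $\Gamma_F$-equivariant family of characters $\zeta_\alpha$ of $E_\alpha^\times$, for $\alpha\in\Phi$, such that $\zeta_{-\alpha}=\zeta_\alpha^{-1}$ and such that $\zeta_\alpha$ is trivial on $E_{\pm\alpha}^\times$ when $\alpha$ is symmetric. Such a family may be prescribed freely on one root in each orbit of $\Gamma_F\times\{\pm1\}$, subject only to the last condition.

If $e$ is even, then $E/K$ has a unique automorphism $\iota_0$ of order two, and we put $\alpha_0=(1,\iota_0)$. This root is symmetric, $E_{\alpha_0}=E$ is ramified over $E_{\pm\alpha_0}$, and $\alpha_0\notin\Sigma$. We define $\zeta_{\alpha,\xi}$ on representatives as follows.
\begin{enumerate}[(a)]
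\item If $\alpha\in\Sigma$ is asymmetric, then $\zeta_{\alpha,\xi}$ is the inflation of $\sgn_\alpha$ on the units, and $\zeta_{\alpha,\xi}(\varpi_0)=1$.
\item If $\alpha\in\Sigma$ is symmetric, then $\zeta_{\alpha,\xi}(y)=\sgn_\alpha(y/\bar y)$.
\item If $\alpha=\alpha_0$, then $\zeta_{\alpha,\xi}(y)=(-1)^{mu\,v_E(y)}$.
\item In all other cases, $\zeta_{\alpha,\xi}$ is trivial.
\end{enumerate}
The characters in (b) and (c) are trivial on $E_{\pm\alpha}^\times$, so these conditions define $\zeta$-data.

\subsection{The main theorem}

\begin{thm}\label{main}
Let $(E/F,\xi)$ be an admissible pair of degree $n/u$, with $\gcd(m,u)=1$. Then $JL({}_F\Pi_\xi)={}_D\Pi_{\xi\cdot{}_D\nu_\xi}$, and
$${}_D\nu_\xi=\varepsilon^{v_E}\prod_{[\alpha]\in\Gamma_F\backslash\Phi}\zeta_{\alpha,\xi}|_{E^\times}.$$
Here $\varepsilon=1$ if $u$ is odd or $p=2$. Otherwise
$$\varepsilon=(-1)^{N+(q^{fN/2}-1)/2},\qquad N=e\bigl(f-\gcd(f,m)\bigr)-\bigl(k-\gcd(k,m)\bigr).$$
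\end{thm}
\begin{proof}
The first assertion is (\ref{rectifier}). Let $y$ be a prime element of $E$. An asymmetric pair of orbits $\pm[\alpha]$ in $\Sigma$, with $\alpha=(1,\iota)$, contributes
$$\zeta_{\alpha,\xi}(y)\,\zeta_{\alpha,\xi}(\iota y)^{-1}=\sgn_\alpha(\alpha(y))$$
to the product. A symmetric orbit in $\Sigma$ also contributes $\sgn_\alpha(\alpha(y))$. The root $\alpha_0$ exists exactly when $e$ is even, and so it accounts for the factor $(-1)^{mu(e-1)}$. By Proposition \ref{values}, the factorization holds at every prime element, and hence on $E^\times$, with
$$\varepsilon=\prod_{\alpha\in\Sigma/\pm}\sgn_\alpha(-1)^{u-1}.$$

It remains to evaluate this sign for even $u$ and odd $p$. Then $\Sigma$ consists of the roots in $\Phi^\circ$ with $j(\alpha)\not\equiv0\bmod d_1$. There are $f-\gcd(f,m)$ such values of $j$, and for each of them the degrees $[E_\alpha:E]$ of the orbits in $\Phi$ add up to $e$. The orbits outside $\Phi^\circ$ come from $\Gal(E/E_0)$ and have degree 1. Exactly $k-\gcd(k,m)$ of them satisfy $j(\alpha)\not\equiv0\bmod d_1$. Hence $\sum_{[\alpha]\subset\Sigma}[E_\alpha:E]=N$.

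Put $Q_\alpha=\#\kk_\alpha$ for asymmetric $\alpha$, and $Q_\alpha=(\#\kk_\alpha)^{1/2}$ for symmetric $\alpha$. Then $\sgn_\alpha(-1)$ is $(-1)^{(Q_\alpha-1)/2}$ in the first case, and $-(-1)^{(Q_\alpha-1)/2}$ in the second. The product of the $Q_\alpha$ over $\Sigma/\pm$ is $q^{fN/2}$. Each symmetric orbit in $\Sigma$ has odd degree, so their number is congruent to $N$ modulo 2. This gives the formula for $\varepsilon$.
\end{proof}

\begin{rmk}\label{example}
For any $\zeta$-data, the product $\prod_{[\alpha]}\zeta_\alpha|_{E^\times}$ is trivial on $F^\times$. Take $n=4$, $m=1$, and $E=E_0$ unramified quadratic over $F$. Then $N=1$, and
$${}_D\nu_\xi(\varpi_F)=\varepsilon=(-1)^{(q+1)/2}\quad\text{for odd }q.$$
If $q\equiv1\bmod4$, this rectifier is therefore not a product of any $\zeta$-data for $\Phi$. With the normalization by the Weil representation, the factorization of \cite{Tam} thus needs the correction $\varepsilon^{v_E}$ in smaller parametric degree.
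\end{rmk}

\end{document}
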